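\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\Gap}[2]{\mathsf{MaxCSP}(\cF)[#1,#2]}
\newcommand{\eps}{\varepsilon}

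\title{Beyond the Square-Root Barrier for Multi-Pass Streaming CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A multi-pass streaming algorithm for a constraint satisfaction problem (CSP) reads a list of constraints on $n$ variables $p$ times, keeps $S$ bits of memory, and estimates the largest fraction of constraints that one assignment satisfies. We prove lower bounds on $pS$ that exceed $\sqrt n$ by a polynomial factor:
\begin{enumerate}
\item Fei, Minzer and Wang (2026) proved that beating the integrality ratio of the basic linear program by $\eps$ requires $pS=\Omega(\sqrt n)$, and left open whether this is optimal. We show that it is not optimal for any CSP: one needs $pS=\Omega(n^{1/2+\delta})$, where $\delta>0$ depends on the CSP and on $\eps$.
\item For Max-Cut, distinguishing value $1/2+\eps$ from value $1/2+\eps/R$ requires $pS\ge n^{1-\delta}$, where $\delta\to0$ as $\eps\to0$ for every fixed $R$.
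\item For Unique Games, approximation within any given constant factor requires $pS=\Omega(n)$ once the alphabet is a large enough constant.
\end{enumerate}
All three results come from one communication lower bound for a noisy hidden partition game. Its proof combines percolation on the edges that a protocol exposes with a second moment estimate for a single player.
\end{abstract}

\tableofcontents

\section{Introduction}

How well can the optimum of a constraint satisfaction problem be estimated by an algorithm that has no room to store the instance? The approximation ratio at which this task becomes hard for multi-pass algorithms is known. Much less is known about the memory needed past that ratio. The best general lower bound on the product of passes and memory has been $\sqrt n$, roughly the cost of finding one cycle in a sparse random graph. This paper shows that the true cost is polynomially larger for every CSP.

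\subsection{Constraint Satisfaction Problems in the Streaming Model}

\begin{definition}
Fix $k\ge2$, a finite alphabet $\Sigma$ with $|\Sigma|\ge2$, and a family $\cF$ of predicates $\Sigma^k\to\{0,1\}$. An \emph{instance} $\cI$ of $\mathrm{CSP}(\cF)$ has a variable set $\cV$ and a nonempty list of $m$ constraints. The $i$-th constraint applies some $f_i\in\cF$ to a tuple of $k$ distinct variables. The \emph{value} $\val_\cI$ is the largest fraction of constraints satisfied by an assignment $\cV\to\Sigma$. The \emph{degree} of $\cI$ is the largest number of constraints containing one variable.
\end{definition}

For $c>s$, the problem $\Gap{c}{s}$ asks to distinguish $\val_\cI\ge c$ from $\val_\cI\le s$, with success probability $2/3$ in each case. A $p$-pass algorithm reads the constraints $p$ times in a fixed adversarial order. We write $S$ for its memory in bits and $n$ for the number of variables.

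The \emph{basic linear program} chooses a distribution $\pi_\sv$ on $\Sigma$ for each variable $\sv$, and a distribution $\mu_i$ on $\Sigma^k$ for each constraint. The marginals of $\mu_i$ must be the distributions of the variables of that constraint. The program maximizes $\frac1m\sum_i\E_{a\sim\mu_i}f_i(a)$. We denote its optimum by $\val^{\mathrm{LP}}_\cI$ and put $\alpha_{\mathrm{LP}}(\cF)=\inf_\cI\val_\cI/\val^{\mathrm{LP}}_\cI$.

Single-pass lower bounds for Max-Cut progressed from $\Omega(\sqrt n)$ \cite{KKS15} to $\Omega(n)$ \cite{KK19}. The linear bound was extended to many CSPs in \cite{CGSVV22}, and to every ratio above $\alpha_{\mathrm{LP}}$ in \cite{FMW26b,STV26}. Below $\alpha_{\mathrm{LP}}$, one pass and sublinear space suffice \cite{ABF26}.

\paragraph{Multi-pass algorithms.} Fei, Minzer and Wang proved $pS=\Omega(n^{1/3})$ first for Max-Cut \cite{FMW25} and then for every CSP above $\alpha_{\mathrm{LP}}$ \cite{FMW26a}. The latter paper also attains every ratio below $\alpha_{\mathrm{LP}}$ with constantly many passes and logarithmic space. To our knowledge, the strongest general lower bound so far is their following theorem.

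\begin{theorem}[{\cite[Theorem 1.2]{FMW26b}}]\label{thm:old}
Let $\cI$ be an instance of $\mathrm{CSP}(\cF)$ with $s=\val_\cI$ and $c=\val^{\mathrm{LP}}_\cI$. For every $\eps>0$, an algorithm for $\Gap{c-\eps}{s+\eps}$ has
$S\ge\max\{\Omega(\sqrt n/p),\ n\cdot2^{-O(p)}\}$.
When $c=1$, this holds even for $\Gap{1}{s+\eps}$.
\end{theorem}

\subsection{Main Results}

Our main theorem raises the exponent $1/2$ in Theorem~\ref{thm:old}, for every gap instance and any number of passes.

\begin{theorem}\label{thm:main}
Let $\cI$ be an instance of $\mathrm{CSP}(\cF)$ with $s=\val_\cI$ and $c=\val^{\mathrm{LP}}_\cI$. There is $\kappa=\kappa(\cI)>0$ such that for all $\eps,\eta\in(0,1)$ with $c-\eps>s+\eta$, every $p$-pass algorithm for $\Gap{c-\eps}{s+\eta}$ has
\[
S=\Omega\big(n^{1/2+\delta}/p\big),\qquad\text{where}\quad\delta=\frac{\kappa\,\eps}{\log(2/\eta)}.
\]
This holds already on instances of bounded degree.
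\end{theorem}

Choose $\cI$ with $s/c$ close to $\alpha_{\mathrm{LP}}(\cF)$, and take the error parameters small. This gives the next corollary, which answers the question left open in \cite[Remark 1.4]{FMW26b}.

\begin{corollary}\label{cor:ratio}
For every $\cF$ and $\eps>0$ there is $\delta>0$ such that every $(\alpha_{\mathrm{LP}}(\cF)+\eps)$-approximation algorithm for $\mathrm{CSP}(\cF)$ has $pS=\Omega(n^{1/2+\delta})$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} allows $c=1$, but it does not improve the last sentence of Theorem~\ref{thm:old}. No general improvement of that sentence by a polynomial factor is possible: $\mathsf{MaxCut}[1,1-\eps]$ can be solved in $O(\log n)$ passes and $O(\sqrt n\log n)$ space \cite{FR26}.
\end{remark}

\subsubsection{Discussion: Almost-Linear and Linear Bounds}

The proof gives an explicit exponent, and this exponent can approach or reach $1$. Linear bounds on $pS$ were obtained in \cite{FMW26b} for predicates supporting two-wise independence and, through gadgets, for some gap of every CSP of unbounded width. The next two results do not rely on either condition.

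\begin{theorem}\label{thm:cut}
Let $R>1$ and $0<\eps<1/3$. Every algorithm for $\mathsf{MaxCut}[\frac12+\eps,\frac12+\frac\eps R]$ has
\[
pS=\Omega\big(n^{1-\log(120R)/\log(1/\eps)}\big).
\]
\end{theorem}

The exponent tends to $1$ as $\eps\to0$ even when $R$ is a large multiple of $\log(1/\eps)$. Such gaps are resolved in polynomial time by semidefinite programming \cite{CW04}.

Let $\mathsf{2Lin}_N$ be the family of predicates ``$a_1-a_2=y$'' with $y\in\mathbb Z_N$. Its instances are Unique Games.

\begin{theorem}\label{thm:ug}
Let $K\ge10$ be an integer and $N=2^{K+1}$. Every algorithm for the problem $\mathsf{MaxCSP}(\mathsf{2Lin}_N)[1/\sqrt K,\,3/K]$ has $pS=\Omega(n)$.
\end{theorem}

\subsubsection{Discussion: The Query Model}

The idea that noise defeats the birthday paradox comes from bounded-degree property testing. Yoshida \cite{Yos11} proved an $n^{1/2+\Omega(1)}$ query lower bound for noisy 2-XOR. Chiplunkar, Kapralov, Khanna, Mousavifar and Peres \cite{CKKMP18} proved that approximating Max-Cut within a factor $2-\eps$ takes $n^{1/2+\Omega(\eps/\log(1/\eps))}$ queries. Theorem~\ref{thm:main} carries this phenomenon over to streaming and to all CSPs.

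Wan and Xu \cite{WX26} recently studied the query complexity of the binary game described next. In our notation, put $a=\log(1/\rho)/\log D$. They prove a lower bound of $\Omega(\sqrt{n\log n})$, and an upper bound of $n^{1/2+2a+o(1)}$ when $a<1/4$. We prove a lower bound of $n^{1/(2-2a)-o(1)}$ for $a\le1/2$, even for communication. A query can be answered with $O(\log n)$ bits of communication, so for small $a$ the two results place the exponent of the game at $1/2+\Theta(a)$.

\subsection{Technical Overview}

\subsubsection{The Noisy Hidden Partition Game}

We analyze a noisy version of the distributional implicit hidden partition (DIHP) game of \cite{KK19,FMW25,FMW26a}. In the binary case, each of $D+1$ players holds a random perfect matching between two sets of $n$ vertices, with a sign on each edge. In the no case the signs are uniform. In the yes case there is a hidden sign vector $x$. The sign of an edge $uv$ is then $x_ux_v$ with probability $\rho$, and is uniform otherwise. We show that distinguishing the two cases takes about $n^{\theta^*}$ bits when $\rho^2D\ge1$, where
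\begin{equation}\label{eq:theta}
\theta^*=\frac{\log D}{2\log(\rho D)}\in\Big(\frac12,1\Big],
\end{equation}
and $\Omega(n)$ bits when $\rho^2D<1$. The condition $\rho^2D<1$ is the Kesten--Stigum condition \cite{KS66}.

\subsubsection{Previous Approaches and Challenges}

The framework of \cite{FMW25,FMW26a,FMW26b} splits a transcript into a set $H$ of exposed edges and pseudorandom information about the other edges. In \cite{FMW26b} the transcript is shown to be uninformative under two conditions. First, $H$ must be acyclic. Second, its weight $\|H\|$, the sum of the squared sizes of its components, must be much smaller than $n$; this measure comes from \cite{KK19}. A protocol with slightly more than $\sqrt n$ bits can violate both conditions, whether or not there is noise.

\subsubsection{Percolating the Exposed Edges}

Call an exposed edge \emph{open} if its label was not replaced by noise. The likelihood ratio of a transcript is an average of nonnegative terms, one for each possible set $\omega\subseteq H$ of open edges. This is the random-cluster representation of Fortuin and Kasteleyn \cite{FK72}. To bound the ratio from below, we need the two conditions only for a typical $\omega$. If $H$ is a $D$-ary tree of depth $h$, then $\|\omega\|$ is about $(\rho D)^{2h}$. This reaches $n$ when $|H|\approx n^{\theta^*}$, which explains \eqref{eq:theta}.

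The difficulty is that $H$ has polynomially many cycles and is built adaptively. We write $H$ as a forest together with extra \emph{links}. We show that a short path meets few links, and that links do not crowd below any node of the forest. These two facts give an operator norm bound on the weighted number of paths in $H$.

\subsubsection{Bounding the Discrepancy One Player at a Time}

The pseudorandom information is handled in \cite{FMW26b} by a Fourier-$\ell_1$ induction over the players, which requires matchings of small density. We want perfect matchings, so that $D$ reflects the true degree. Since only a lower bound on the likelihood ratio is needed, it suffices to show that each player's factor is close to $1$ in $L^2$, under the measure defined by $\omega$. Section~\ref{sec:disc} proves this directly. The paper uses no lemma of \cite{FMW26b} as a black box.

\subsection{Open Problems}
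\begin{enumerate}
\item We do not claim that \eqref{eq:theta} is optimal. A heuristic in \cite{WX26} suggests the exponent $1/(2-4a)$, which would make the game linearly hard whenever $\rho^4D<1$.
\item We know no algorithm for $\mathsf{MaxCut}[1-\eps,\frac12+\eps]$ with $pS\le n^{1-\Omega(1)}$; the query version of this question is posed in \cite{FR26}. Such an algorithm, together with Theorem~\ref{thm:main}, would give a streaming problem whose exponent lies strictly between $1/2$ and $1$.
\item For which CSPs does the $\sqrt n$ bound remain tight under perfect completeness?
\end{enumerate}

\section{Preliminaries}

\subsection{General Notations}

We write $t^+=\max\{t,0\}$ and take $0^0=1$. From Section~\ref{sec:comm} on, $C$ denotes a large constant that may change between occurrences. It may depend on the fixed parameters of the game. It never depends on $n$, on the small parameter $\gamma$, or on a summation index. Throughout, $n$ is assumed large enough.

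\paragraph{Hypergraphs.} An \emph{edge} is a $k$-tuple of distinct vertices. Edges owned by different players count as different, even if they have the same vertices. For a set $H$ of edges, the \emph{incidence graph} $\cB(H)$ is a bipartite graph. Its \emph{nodes} are the edges of $H$ and the vertices they cover, and an \emph{incidence} joins each edge to each of its vertices. We call $H$ \emph{acyclic} if $\cB(H)$ is a forest. If $V_1,\dots,V_t$ are the vertex sets of the components of $\cB(H)$, the \emph{weight} of $H$ is $\|H\|=\sum_j|V_j|^2$.

Paths are simple and directed, and may consist of one node. The length $|P|$ of a path is its number of incidences.

\subsection{Hypercontractivity}

A function on a product space has \emph{degree} at most $d$ if it is a sum of functions that each depend on at most $d$ coordinates.

\begin{proposition}[{\cite[Theorem 10.21]{OD14}}]\label{prop:hyper}
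Let $\nu$ be a distribution on a finite set with all probabilities at least $\nu_{\min}>0$. Let $Q$ be a real function of degree at most $d$ of independent samples from $\nu$. Then $\|Q\|_r\le(r/\nu_{\min})^{d/2}\|Q\|_2$ for all $r\ge2$.
\end{proposition}

\section{Streaming Lower Bounds from Communication Complexity}

\subsection{The Communication Game}

\begin{definition}\label{def:template}
A \emph{template} has a finite set $\cV$, and for each $\sv\in\cV$ a distribution $\pi_\sv$ of full support on a finite set. It has $K$ \emph{players}. Player $i$ comes with a tuple $(\sv_{i,1},\dots,\sv_{i,k})$ of distinct elements of $\cV$, a distribution $\nu_i$ of full support on a finite set of \emph{labels}, and a function $w_i(y,a)\ge0$. Here $y$ is a label and $a$ is an outcome of $\pi_{\sv_{i,1}}\otimes\dots\otimes\pi_{\sv_{i,k}}$. We require that
\begin{align}
\E_{y\sim\nu_i}\,w_i(y,a)&=1\quad\text{for every }a,\label{eq:T1}\\
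\E_a\,[\,w_i(y,a)\mid a_j\,]&=1\quad\text{for every }y\text{ and every }j\in[k].\label{eq:T2}
\end{align}
The \emph{degree} $\Delta$ of the template is the largest number of players whose tuples contain a given element of $\cV$.
\end{definition}

\begin{definition}
Fix a template and $\rho\in(0,1)$. The \emph{noisy DIHP game} has vertex set $\cV\times[n]$, and the sets $\{\sv\}\times[n]$ are called \emph{clouds}. Player $i$ receives a uniformly random perfect matching $M_i$ of her $k$ clouds, that is, $n$ disjoint edges with one vertex in each cloud. She also receives a label $y_e$ for each $e\in M_i$. The matchings are independent.
\begin{enumerate}
\item Under $\Dno$, the labels are independent, and those of player $i$ have law $\nu_i$.
\item Under $\Dyes$, a hidden vector $x$ is drawn, independently of the matchings, from the product measure $\pi$ in which $x_{(\sv,t)}\sim\pi_\sv$. Given $x$ and the matchings, the labels are independent, and $e\in M_i$ gets label $y$ with probability $\nu_i(y)\big(1-\rho+\rho\,w_i(y,x_e)\big)$.
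\end{enumerate}
\end{definition}

A protocol is deterministic and uses a shared blackboard. Its \emph{cost} is the largest number of bits it writes. Its \emph{advantage} is the absolute difference between its acceptance probabilities under $\Dyes$ and $\Dno$.

\begin{theorem}\label{thm:comm}
Fix a template of degree $\Delta$, a real number $D\ge\max\{2,(k-1)(\Delta-1)\}$, and $\rho\in(0,1)$.
\begin{enumerate}
\item If $\rho^2D<1$, there is $\gamma_0>0$ such that every protocol of cost at most $\gamma_0n$ has advantage less than $0.1$.
\item If $\rho^2D\ge1$ and $0<\theta<\theta^*$, with $\theta^*$ as in \eqref{eq:theta}, then every protocol of cost at most $n^\theta$ has advantage less than $0.1$.
\end{enumerate}
\end{theorem}

Sections~\ref{sec:comm} to~\ref{sec:disc} prove this theorem.

\subsection{Streaming Lower Bounds}

Suppose each player converts her input into a list of constraints on $\cV\times[n]$. Suppose also that with probability $1-o(1)$ the combined instance has value at least $c'$ under $\Dyes$, and at most $s'$ under $\Dno$. We then say that the game \emph{reduces} to $\Gap{c'}{s'}$.

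In this case the players can run a streaming algorithm by writing its memory on the blackboard after each list. After fixing its random bits, we get a protocol of cost at most $KpS+1$ and advantage at least $1/3-o(1)$. Hence Theorem~\ref{thm:comm} bounds $pS$ from below. Padding with unused variables handles sizes that are not multiples of $|\cV|$.

The next lemma adapts the reduction of \cite{FMW26a}.

\begin{lemma}\label{lem:reduction}
Let $\cI$ have variable set $\cV$, $m$ constraints, degree $d$ and value $s$. Let $(\pi_\sv),(\mu_i)$ be a feasible LP solution of objective value $c$. Let $c_0$ be the expected fraction of constraints satisfied by an assignment drawn from $\bigotimes_\sv\pi_\sv$. Choose $\beta\in(0,1/2]$ with $\beta\mu_i(a)\le\prod_j\pi_{\sv_{i,j}}(a_j)$ for all $i$ and $a$. For $\eta\in(0,1)$ put
\[
B=\left\lceil\frac{16k^2|\cV|\ln|\Sigma|}{\beta^2\eta^2m}\right\rceil.
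\]
Then there is a template of degree $Bd$ whose game reduces to $\Gap{c'}{s+\eta}$ for every $\rho$ and every $c'<\rho c+(1-\rho)c_0$. The resulting instances have degree at most $Bd$.
\end{lemma}

\begin{proof}
Restrict each $\pi_\sv$ to its support. Give each constraint $i$ to $B$ players. Their labels are bits that equal $1$ with probability $\beta$, and their function is
\[
w(1,a)=\frac{\mu_i(a)}{\prod_j\pi_{\sv_{i,j}}(a_j)},\qquad w(0,a)=\frac{1-\beta w(1,a)}{1-\beta}.
\]
Condition \eqref{eq:T1} is immediate, and \eqref{eq:T2} is the marginal condition of the LP. Each of these players applies $f_i$ to every edge with label $1$. Write $L=Bmn$ for the total number of edges.

The edges of one player are disjoint, so under either distribution her labels are independent with mean $\beta$. The instance therefore has $(1\pm o(1))\beta L$ constraints with probability $1-o(1)$.

Under $\Dyes$, given a player's matching, her pairs $(x_e,y_e)$ are independent and identically distributed. By the law of large numbers, $x$ satisfies $(\rho c+(1-\rho)c_0\pm o(1))\beta L$ constraints with probability $1-o(1)$.

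Under $\Dno$, fix an assignment to $\cV\times[n]$. Reading it at one random vertex of each cloud gives a random assignment for $\cI$. So it satisfies at most $s\beta L$ constraints in expectation. Reveal the $L$ labeled edges one at a time, in the order of their first vertices within each player. Two outcomes of one step can be coupled, using $k-1$ transpositions, so that the final inputs differ in at most $k$ edges. By Azuma's inequality, the expectation is exceeded by $\eta\beta L/2$ with probability at most
\[
\exp\big(-\eta^2\beta^2L/(8k^2)\big)\le|\Sigma|^{-2|\cV|n}.
\]
A union bound over all assignments finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:comm}]
Apply Lemma~\ref{lem:reduction} to an optimal LP solution, with $\rho=1-\eps/2$. Then $c-\eps<\rho c$. We may take $D=C_\cI/\eta^2$, where $C_\cI\ge4$ depends only on $\cI$, so that $\rho^2D\ge1$. With $a=\ln(1/\rho)/\ln D$ we get
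\[
\theta^*=\frac1{2-2a}>\frac12+\frac a2\ge\frac12+\frac{\eps}{4\ln(C_\cI/\eta^2)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut} assuming Theorem~\ref{thm:comm}]
Put $\eta=\eps/R$. Let $\cI$ be the complete graph on $\lceil1/\eta\rceil+1$ vertices, whose value is at most $1/2+\eta/2$. Take each $\pi_\sv$ uniform and each $\mu_i$ uniform on $\{01,10\}$. Then $c=1$ and $c_0=\beta=1/2$. Lemma~\ref{lem:reduction} with error $\eta/2$ gives a template of degree at most $2048\ln2/\eta^2+\lceil1/\eta\rceil\le1500/\eta^2$.

Take $D=1500/\eta^2$ and $\rho=3\eps$. Then $\rho c+(1-\rho)c_0>1/2+\eps$, and $1\le\rho^2D\le(120R)^2$. Therefore
\[
\theta^*=\frac{\log D}{\log D+\log(\rho^2D)}>1-\frac{\log(120R)}{\log(1/\eps)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ug} assuming Theorem~\ref{thm:comm}]
Use two clouds and $K$ players. Hidden values and labels are uniform on $\mathbb Z_N$, and $w(y,a)=N\cdot\mathbf 1\{a_1-a_2=y\}$. Every labeled edge becomes an equation. Take $D=K-1$ and $K^{-1/2}<\rho<(K-1)^{-1/2}$, so that $\rho^2D<1$.

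Under $\Dyes$, the hidden vector satisfies at least a $\rho-o(1)$ fraction of the $Kn$ equations with probability $1-o(1)$. Under $\Dno$, the probability that some assignment satisfies $3n$ of them is at most $N^{2n}2^{Kn}N^{-3n}=2^{-n}$. Now apply Theorem~\ref{thm:comm}(1).
\end{proof}

\section{Communication Lower Bound for Noisy DIHP}\label{sec:comm}

This section states a decomposition lemma and a discrepancy lemma, and derives Theorem~\ref{thm:comm} from them. Unless stated otherwise, $\Prb$ refers to $\Dno$.

\subsection{Pseudorandomness Notions}

Fix a player. For a labeled partial matching $z$ on her clouds, let $\Omega_z$ be the set of her inputs that contain $z$. The following notion is from \cite{FMW25,FMW26a}.

\begin{definition}
Let $\emptyset\ne A\subseteq\Omega_z$. The pair $(z,A)$ is \emph{global} if $\Prb[A\mid\Omega_{z'}]\le2^{|z'|-|z|}\,\Prb[A\mid\Omega_z]$ for every labeled partial matching $z'\supseteq z$.
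\end{definition}

Put $\lambda=2(2\mathrm e/n)^{k-1}$.

\begin{proposition}\label{prop:spread}
Let $(z,A)$ be global with $|z|\le n/2$, and let $F$ be a set of $h$ unlabeled edges that are not edges of $z$. Conditioned on $\Omega_z$, and also conditioned on $A$, the player's matching contains $F$ with probability at most $\lambda^h$.
\end{proposition}

\begin{proof}
Put $n'=n-|z|\ge n/2$. Conditioned on $\Omega_z$, the probability is either $0$ or $((n'-h)!/n'!)^{k-1}$, which is at most $(\mathrm e/n')^{(k-1)h}$. By Bayes' rule, globalness says that $\Prb[\Omega_{z'}\mid A]\le2^{|z'|-|z|}\Prb[\Omega_{z'}\mid\Omega_z]$. Sum this over the labelings of $F$.
\end{proof}

\subsection{``Good'' Rectangles}

\begin{definition}
A \emph{structured rectangle} is a product $R=A_1\times\dots\times A_K$ together with $z_1,\dots,z_K$ such that every $(z_i,A_i)$ is global. Its \emph{exposed edges} are $H(R)=\bigcup_iz_i$. Its \emph{potential} is $\Phi(R)=\sum_i\Phi(z_i,A_i)$, where
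\[
\Phi(z,A)=|z|+\log_2\big(1/\Prb[A\mid\Omega_z]\big).
\]
For $\omega\subseteq H(R)$, the pair $(R,\omega)$ is \emph{$W$-good} if $\Phi(R)\le W$, $\omega$ is acyclic, and $\|\omega\|\le W$.
\end{definition}

For a labeled edge $e$ of player $i$, write $w_e(x)=w_i(y_e,x_e)$. Given $R$ and $\omega\subseteq H(R)$, define
\begin{equation}\label{eq:gf}
g_\omega(x)=\prod_{e\in\omega}w_e(x),\qquad
f_i(x)=\E\Big[\prod_{e\in M_i\setminus z_i}\big(1-\rho+\rho\,w_e(x)\big)\Bigm|A_i\Big],
\end{equation}
and put $Z(R,\omega)=\E_{x\sim\pi}\big[g_\omega(x)\prod_if_i(x)\big]$. All these quantities are nonnegative.

The density of $\Dyes$ with respect to $\Dno$ is $\E_x\prod_e(1-\rho+\rho w_e(x))$, where the product runs over all input edges. Average this over $R$, and expand the factors that belong to $H(R)$. This gives
\begin{equation}\label{eq:ratio}
\Dyes(R)=\Dno(R)\cdot\E_\omega Z(R,\omega).
\end{equation}
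Here and below, a \emph{random} $\omega$ contains each edge of $H(R)$ independently with probability $\rho$.

\subsection{Two Main Lemmas}

\begin{lemma}[Decomposition lemma]\label{lem:decomp}
For every small enough $\gamma>0$ there is $\gamma_0>0$ with the following property. Let $\Pi$ be a protocol that obeys the cost bound in either part of Theorem~\ref{thm:comm}. Then the input space can be partitioned into structured rectangles on which $\Pi$ is constant, so that the following holds. If $R$ is the rectangle containing a sample from $\Dno$, and $\omega\subseteq H(R)$ is random, then $(R,\omega)$ is $\gamma n$-good with probability at least $0.95$.
\end{lemma}

\begin{lemma}[Discrepancy lemma]\label{lem:disc}
For every small enough $\gamma>0$, every $\gamma^2n$-good pair $(R,\omega)$ satisfies $Z(R,\omega)\ge0.99$.
\end{lemma}

\subsection{Communication Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:comm} assuming Lemmas~\ref{lem:decomp} and~\ref{lem:disc}]
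Fix a small $\gamma$ and apply Lemma~\ref{lem:decomp} with parameter $\gamma^2$. For a rectangle $R$ of the partition, let $G(R)$ be the probability over $\omega$ that $(R,\omega)$ is $\gamma^2n$-good. Since $Z\ge0$, identity \eqref{eq:ratio} and Lemma~\ref{lem:disc} give $\Dyes(R)\ge0.99\,G(R)\,\Dno(R)$. Hence
\[
\sum_R\min\{\Dyes(R),\Dno(R)\}\ge0.99\cdot0.95>0.9.
\]
As $\Pi$ is constant on each rectangle, its advantage is less than $0.1$.
\end{proof}

\section{The Decomposition Lemma}\label{sec:decomp}

\subsection{Transforming Protocols into Global Protocols}

The first step is the density-restoring partition of \cite{GPW17}, in the form used in \cite{FMW25,FMW26a}.

\begin{lemma}\label{lem:global}
Let $\Pi$ have cost $T$. There are $T+1$ successively finer partitions of the input space into structured rectangles, such that $\Pi$ is constant on each part of the last one. Let $R_0,\dots,R_T$ be the parts containing a sample from $\Dno$, and put $H_t=H(R_t)$. Then $\emptyset=H_0\subseteq\dots\subseteq H_T$, each \emph{batch} $H_{t+1}\setminus H_t$ belongs to one player, and $\E\,\Phi(R_T)\le3T$.
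\end{lemma}

\begin{proof}
Pad $\Pi$ so that it always writes $T$ bits. Start with the whole input space, which has potential $0$. Each bit replaces the speaker's pair by a pair $(z,A)$ with the same $z$ and a smaller set. This raises the expected potential by the entropy of the bit, which is at most $1$.

We then split $A$ into global parts. Put $A^{\ge1}=A$. While $A^{\ge j}$ is nonempty, choose $z^j\supseteq z$ to maximize $2^{-|z^j|}\Prb[A^{\ge j}\mid\Omega_{z^j}]$. Set $A^j=A^{\ge j}\cap\Omega_{z^j}$ and $A^{\ge j+1}=A^{\ge j}\setminus A^j$. By maximality, $(z^j,A^j)$ is global. Comparing $z^j$ with $z$ gives
\[
\Phi(z^j,A^j)\le\Phi(z,A)+\log_2(1/t_j),\qquad\text{where }t_j=\Prb[A^{\ge j}\mid A].
\]
The expected increase is thus at most $\sum_j(t_j-t_{j+1})\log_2(1/t_j)\le\int_0^1\log_2(1/t)\,\mathrm dt<2$.
\end{proof}

Fix this process and a number $q\le n/2$. Call a time $t$ \emph{early} if $|H_t|\le q$, and let $H^*$ be $H_t$ at the last early time. Note that the edges of one batch are pairwise disjoint.

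\subsection{Open Edges Rarely Form a Cycle}

The following lemma is the only property of the process that we need. It loses nothing in the number of rounds.

\begin{lemma}\label{lem:witness}
Fix $d\ge1$. Suppose that at each early time $t$, the rectangle $R_t$ determines a finite set $\cW_t$ of \emph{witnesses}. Each witness specifies a list of $d$ pairs of distinct vertices. A \emph{completion} is a witness together with distinct edges $e_1,\dots,e_d$ such that, for some early $t$, the witness lies in $\cW_t$, the edges lie in $H_{t+1}\setminus H_t$, and $e_l$ contains the $l$-th pair. Then the expected number of completions is at most $(C/n)^d\cdot\E\,|\bigcup_t\cW_t|$.
\end{lemma}

\begin{proof}
Fix a potential witness. Condition on the first time $t_0$ at which it belongs to $\cW_{t_0}$, and on $R_{t_0}$. The edges of any completion belong to one player and are not in $H_{t_0}$. There are at most $Kn^{(k-2)d}$ candidates for $(e_1,\dots,e_d)$. By Proposition~\ref{prop:spread}, each is present in the input with probability at most $\lambda^d$. Now sum over witnesses.
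\end{proof}

To sample $\omega\subseteq H_T$, declare each possible edge \emph{open} with probability $\rho$, independently of the other edges and of the input. Let $\omega_t$ be the set of open edges of $H_t$, so that $\omega=\omega_T$. The next proof follows the cycle count in \cite[Section 5.2]{FMW26b}.

\begin{lemma}\label{lem:cycle}
For small $\gamma$, the probability that $|H_T|\le q$, $\|\omega\|\le\gamma n$ and $\omega$ is not acyclic is at most $C\gamma$.
\end{lemma}

\begin{proof}
Condition on which edges are open, and fix $d\ge1$. If $\|\omega_t\|\le\gamma n$, let $\cW_t$ consist of the lists $(u_1,v_1),\dots,(u_d,v_d)$ of pairs of distinct vertices in which $v_l$ and $u_{l+1}$ lie in a common component of $\cB(\omega_t)$ for every $l$, with indices modulo $d$. Otherwise let $\cW_t$ be empty. Components only grow, so there are at most $(\gamma n)^d$ witnesses in total.

Suppose the event in the lemma occurs, and take a cycle in $\cB(\omega)$. Let $e_1,\dots,e_d$ be its edges from the latest batch $H_{t+1}\setminus H_t$ that it meets, in cyclic order. These edges are disjoint, so consecutive ones are joined by paths in $\cB(\omega_t)$. Hence they complete a witness. By Lemma~\ref{lem:witness}, the probability is at most $\sum_{d\ge1}(C\gamma)^d$.
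\end{proof}

\subsection{Counting Paths}

It remains to bound $\|\omega\|$. Define
\[
\Psi(H)=\sum_{P\text{ a path in }\cB(H)}\rho^{|P|/2}.
\]
A path between two vertices passes through $|P|/2$ edges. Also $|V|^2\le2|V|(|V|-1)$ when $|V|\ge2$. Therefore
\begin{equation}\label{eq:omega}
\E\big[\,\|\omega\|\bigm|H_T\big]\le2\Psi(H_T).
\end{equation}

Let $H$ be a set of input edges. Every node of $\cB(H)$ has degree at most $\Delta_*=\max\{k,\Delta\}$. In any rooted forest inside $\cB(H)$, a non-root vertex has at most $\Delta-1$ children and a non-root edge has at most $k-1$. Consequently,
\begin{equation}\label{eq:desc}
\text{each node has at most }\Delta_*^2D^{i/2}\text{ descendants at depth }i\text{ below it.}
\end{equation}

\begin{lemma}\label{lem:count}
Fix $\rho_1\in(\rho,1)$. Partition the incidences of $\cB(H)$ into a rooted spanning forest and a set of \emph{links}. Suppose that for some $\Gamma,\Lambda\ge1$ and positive integers $j_0,\ell_0$:
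\begin{enumerate}
\item for every $i\ge0$, each node has at most $\Gamma\rho_1^{-i}$ descendants at depth $i$ below it;
\item at most $\Lambda\rho_1^{-i}$ of these descendants are endpoints of links;
\item each path of length at most $\ell_0$ contains at most $j_0$ links.
\end{enumerate}
There is a constant $C_1$, depending only on $\rho,\rho_1,k,\Delta$, such that $\ell_0\ge C_1j_0\log(C_1\Lambda)$ implies
\[
\Psi(H)\le C_1|H|\,\Gamma\,(C_1\Lambda)^{j_0}.
\]
\end{lemma}

\begin{proof}
We use three matrices indexed by nodes. The matrix $U$ has a $1$ in position $(v,v')$ when $v'$ is the parent of $v$, and zeros elsewhere. The matrix $L$ is the adjacency matrix of the links. The matrix $J$ is the diagonal projection onto the endpoints of links.

Each row of $U^i$ has at most one nonzero entry. So $(U^i)^\top U^i$ is diagonal, and its entries count descendants at depth $i$. The same holds for $JU^i$, counting only endpoints of links. Thus the operator norms satisfy $\|U^i\|^2\le\Gamma\rho_1^{-i}$ and $\|JU^i\|^2\le\Lambda\rho_1^{-i}$.

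Put $\rho_2=\sqrt{\rho\rho_1}$ and $E=\sum_{i\ge0}\rho_2^{i/2}U^i$. Summing geometric series gives $\|E\|^2\le C\Gamma$ and $\|JE\|^2\le C\Lambda$. Since $L=JLJ$ and $\|L\|\le\Delta_*$, we get $\|E^\top LE\|\le C\Lambda$.

A path in the forest goes up and then down, so it contributes $\rho_2^{|P|/2}$ to an entry of $EE^\top$. There are at most $(k+1)|H|$ nodes. Hence
\[
\sum_{P\text{ with }j\text{ links}}\rho_2^{|P|/2}\le\mathbf 1^\top E\,(E^\top LE)^jE^\top\mathbf 1\le C|H|\,\Gamma\,(C\Lambda)^j.
\]
By the third hypothesis, a path with $j$ links has length at least $\ell_0(j-j_0)^+/j_0$. Therefore
\[
\Psi(H)\le C|H|\,\Gamma\sum_{j\ge0}(C\Lambda)^j(\rho/\rho_2)^{\ell_0(j-j_0)^+/(2j_0)}.
\]
The assumption on $\ell_0$ makes $(\rho/\rho_2)^{\ell_0/(2j_0)}\le1/(2C\Lambda)$. The sum is then at most $3(C\Lambda)^{j_0}$.
\end{proof}

\subsection{The Linear Regime}

When $\rho^2D<1$, we can bound $\Psi$ for all small sets of edges at once. The proof uses two familiar facts. Random hypergraphs are locally sparse \cite{BOT02}, and locally sparse graphs contain long paths of degree-two nodes \cite{ABLT06,CMM09}.

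\begin{lemma}\label{lem:linear}
If $\rho^2D<1$, there is $\gamma_1>0$ such that with probability $1-o(1)$, every set $H$ of at most $\gamma_1n$ input edges has $\Psi(H)\le C|H|$.
\end{lemma}

\begin{proof}
Take $\rho_1=D^{-1/2}$, $\Gamma=\Lambda=\Delta_*^2$ and $j_0=1$. By \eqref{eq:desc}, the first two hypotheses of Lemma~\ref{lem:count} hold for any choice of forest. Fix a constant $\ell_0$ that is large enough for that lemma, and put $\xi=1/(12\ell_0)$. It remains to choose the links.

\paragraph{Step 1: local sparsity.} Suppose that some $m$ input edges cover fewer than $(k-1-\xi)m$ vertices. They then lie in a set of $v=\lfloor(k-1-\xi)m\rfloor$ vertices, where $v=\Theta(m)$. The probability of this is at most
\[
\binom{|\cV|n}{v}\binom{Kv^k}{m}\lambda^m\le C^m(n/m)^v(m/n)^{(k-1)m}\le\big(C(m/n)^\xi\big)^m.
\]
For small $\gamma_1$, the sum over $1\le m\le\gamma_1n$ is $o(1)$. Assume that no such set of edges exists.

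Consider a subgraph of $\cB(H)$ whose nodes include exactly $m$ edges of $H$. Adding the missing incidences and vertices of these edges, and deleting isolated vertices, does not decrease the number of incidences minus the number of nodes. So this difference is at most $km-m-(k-1-\xi)m=\xi m$. Thus every subgraph with $v$ nodes has at most $(1+\xi)v$ incidences.

\paragraph{Step 2: choosing the links.} We show that every subgraph of $\cB(H)$ has a set of links whose removal leaves a forest, and such that no path of length at most $\ell_0$ contains two links. We use induction on the number of incidences.

If some node has degree one, delete its incidence and use induction. If some component is a cycle, put one link on it and use induction on the rest.

Otherwise, take a component with $v$ nodes and $v'>0$ incidences. Its minimum degree is at least two. Its incidences split into \emph{threads}: paths, possibly closed, whose inner nodes have degree two and whose ends have degree at least three. The number of threads is
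\[
\frac12\sum_{u:\,\deg u\ge3}\deg u\le\frac32\sum_u(\deg u-2)=3(v'-v)\le3\xi v.
\]
So some thread has length at least $1/(3\xi)=4\ell_0$. Delete it, use induction, and make its middle incidence a link. The rest of the thread forms two pendant paths, so removing all links leaves a forest. A path of length at most $\ell_0$ through the new link stays inside the thread. A path of that length between two old links cannot use the thread. This completes the induction, and Lemma~\ref{lem:count} applies.
\end{proof}

\subsection{The Polynomial Regime}

When $\rho^2D\ge1$, we use the order in which the edges were exposed.

\begin{lemma}\label{lem:poly}
Suppose $\rho^2D\ge1$, $0<\theta<\theta^*$ and $q=300n^\theta$. Then $\Psi(H^*)\le n^{1-\Omega(1)}$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Put $a=\log(1/\rho)/\log D\le1/2$, so that $\theta^*=1/(2-2a)$. Choose $a_1\in(0,a)$ with $\theta(2-2a_1)<1$, and put $\rho_1=D^{-a_1}>\rho$. We verify the three hypotheses of Lemma~\ref{lem:count} in turn.

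\paragraph{Step 1: the forest.} Let $e\in H_{t+1}\setminus H_t$ be an edge of $H^*$. Call a vertex of $e$ \emph{old} if it is covered by $H_t$. If $e$ has no old vertex, make $e$ a root. Otherwise make its first old vertex its parent. The vertices of $e$ that are not old become its children, and its remaining incidences are links. Call $e$ \emph{closing} if it has at least two old vertices. Every link is incident to a closing edge. The ancestors of a node are fixed at the time the node appears.

By \eqref{eq:desc}, the number of descendants at depth $i$ below a node is at most
\[
\min\{\Delta_*^2D^{i/2},(k+1)q\}\le C(D^{i/2})^{2a_1}q^{1-2a_1}=\Gamma\rho_1^{-i},\qquad\text{where }\Gamma=Cq^{1-2a_1}.
\]
Our choice of $a_1$ gives $q\Gamma\le n^{1-\Omega(1)}$.

\paragraph{Step 2: links do not crowd below a node.} Fix a possible node $\alpha$ and a depth $i\ge1$. Call a pair of distinct vertices \emph{eligible} at an early time $t$ if both are covered by $H_t$ and one of them lies at depth $i$ or $i-1$ below $\alpha$. At most $B=2kq\Gamma\rho_1^{-i}$ pairs are ever eligible.

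Call an edge of $H^*$ \emph{counted} if it contains a pair that was eligible just before its batch. Let $X$ be the number of counted edges. Consider a link between an edge $e$ and a vertex $v$. If $e$ or $v$ lies at depth $i$ below $\alpha$, then $v$ and the parent of $e$ form such a pair, so $e$ is counted. Hence at most $(k+1)X$ endpoints of links lie at depth $i$ below $\alpha$.

Split any set of $j\ge1$ counted edges into the $d\ge1$ edges of its latest batch and the $j-d$ earlier ones. Take as witnesses at time $t$ all sets of $j-d$ counted edges of $H_t$, each together with a list of $d$ eligible pairs. Lemma~\ref{lem:witness} gives
\[
\E\binom Xj\le\sum_{d=1}^j(CB/n)^d\;\E\binom X{j-d}.
\]
Since $q\Gamma=o(n)$, we have $CB/n\le\rho_1^{-i}$. Induction on $j$ now gives $\E\binom Xj\le(2\rho_1^{-i})^j$. Using $\binom Xj\ge(X/j)^j$ for $X\ge j$, we get
\[
\Prb\big[X\ge4j\rho_1^{-i}\big]\le2^{-j}.
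\]
Take $j=\lceil(k+2)\log_2n\rceil$, and take a union bound over the $O(n^{k+1})$ choices of $(\alpha,i)$. With probability $1-o(1)$, the second hypothesis holds with $\Lambda=O(\log n)$. The case $i=0$ is trivial.

\paragraph{Step 3: short paths contain few links.} Put $\kappa=(1-\theta)/7$ and $\ell_0=\lfloor\kappa\log n/\log\Delta_*\rfloor$. Call a path \emph{short} if its length is at most $\ell_0$. At most $Q=\Delta_*^{\ell_0+1}=O(n^\kappa)$ short paths start at any node. So $\cB(H^*)$ has at most $(k+1)qQ\le n$ short paths.

For real $s>0$, let $h(s)$ be the expected number of short paths in $\cB(H^*)$ with at least $s-1$ closing edges. We claim that for $s>1$,
\begin{equation}\label{eq:rec}
h(s)\le\sum_{d\ge1}n^{-2\kappa d}\,h\big(s/(d+1)\big).
\end{equation}

Trim a path counted by $h(s)$ so that it starts and ends at closing edges, keeping all its closing edges. Each trimmed path arises from at most $Q^2$ short paths. Let $e_1,\dots,e_d$ be its edges from the latest batch $H_{t+1}\setminus H_t$ that it meets, in order. Deleting them leaves pieces $P_0,\dots,P_d$.

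The $e_l$ are disjoint, so every inner piece contains an edge of $H_t$. So does every nonempty outer piece, because the trimmed path starts and ends at edges. Hence all nonempty pieces are paths in $\cB(H_t)$. If $P_0$ is empty then $e_1$ is closing, and if $P_d$ is empty then $e_d$ is closing. In these cases we replace the empty piece by a single old vertex of that edge. As a closing edge has two old vertices, we can do this so that for every $l$, the last node of $P_{l-1}$ and the first node of $P_l$ are distinct vertices of $e_l$.

Some piece has at least $(s-1-d)/(d+1)=s/(d+1)-1$ closing edges. Take as witnesses at time $t$ all tuples $(P_0,\dots,P_d)$ of short paths in $\cB(H_t)$ in which some path has this many closing edges, and in which the $d$ pairs just described consist of distinct vertices. The trimmed path is determined by the resulting completion. Lemma~\ref{lem:witness} therefore gives
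\[
h(s)\le Q^2\sum_{d\ge1}(C/n)^d\,(d+1)\big((k+1)qQ\big)^d\,h\big(s/(d+1)\big).
\]
Since $qQ^3/n=O(n^{-4\kappa})$, this proves \eqref{eq:rec}.

Next we show that $h(s)\le n\,s^{-\kappa\log_2n}$ for all $s>0$. For $s\le1$ this follows from $h(s)\le n$. For $s>1$, use induction on $\lceil\log_2s\rceil$, together with \eqref{eq:rec} and the bounds
\[
(d+1)^{\kappa\log_2n}\le n^{\kappa d},\qquad\sum_{d\ge1}n^{-\kappa d}\le1.
\]
Taking $s=2^{2/\kappa}$ gives $h(s)\le1/n$. So with probability $1-o(1)$, every short path has fewer than $s$ closing edges. It then has at most $j_0=\lceil2s\rceil=O(1)$ links.

Finally, $\ell_0=\Theta(\log n)$ and $\Lambda=O(\log n)$, so Lemma~\ref{lem:count} applies. It gives $\Psi(H^*)\le q\Gamma(\log n)^{O(1)}\le n^{1-\Omega(1)}$.
\end{proof}

\subsection{Most Rectangles Are ``Good''}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Use the last partition of Lemma~\ref{lem:global}. Put $q=300\gamma_0n$ if $\rho^2D<1$, and $q=300n^\theta$ otherwise. Take $\gamma_0$ small enough that $q\le\min\{\gamma,1/2\}\,n$, and that $q\le\gamma_1n$ in the first case.

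By Markov's inequality, $\Phi(R_T)\le q$ with probability at least $0.99$. In that case $H_T=H^*$. By Lemma~\ref{lem:linear} or Lemma~\ref{lem:poly}, after decreasing $\gamma_0$ if necessary, $\Psi(H^*)\le\gamma n/200$ with probability $1-o(1)$. When both events hold, \eqref{eq:omega} shows that $\|\omega\|>\gamma n$ has conditional probability at most $0.01$. By Lemma~\ref{lem:cycle}, a cycle in $\omega$ adds at most $C\gamma\le0.01$ to the failure probability. The total is at most $0.03+o(1)$.
\end{proof}

\section{One-Sided Discrepancy of Good Rectangles}\label{sec:disc}

Fix a $\gamma^2n$-good pair $(R,\omega)$, and write $g=g_\omega$. Call the vertex sets $V_1,\dots,V_t$ of the components of $\cB(\omega)$ \emph{clusters}. Let $V$ be their union. Then $|V|\le\sum_l|V_l|^2\le\gamma^2n$.

\subsection{Analyzing the Structured Part}

\begin{lemma}\label{lem:structured}
The function $g$ is a probability density with respect to $\pi$, and $g\le C^{\gamma^2n}$. Under this density, each coordinate of $x$ has the same law as under $\pi$. Moreover, the restrictions of $x$ to the clusters and the coordinates outside $V$ are mutually independent.
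\end{lemma}

\begin{proof}
Root a component at any vertex $v$. An edge farthest from $v$ has $k-1$ vertices that differ from $v$ and lie in no other edge. By \eqref{eq:T2}, integrating out these vertices removes the factor of that edge. Repeating this shows that, for each value of $x_v$, the product of the factors in the component integrates to $1$. Since $g$ is a product over components, the statements about its law follow. The upper bound holds because $|\omega|\le|V|$.
\end{proof}

We write $\E_g$ for expectation under this density, and $\|f\|_g=(\E_gf^2)^{1/2}$. For each vertex $v$, fix a real orthonormal basis $\chi_{v,0}=1,\chi_{v,1},\dots$ for functions of $x_v$, using the same basis throughout a cloud. For a vector $b$ of indices, put $\chi_b=\prod_v\chi_{v,b_v}$. Let $\operatorname{supp}b$ be the set of $v$ with $b_v\ne0$, and let $|b|$ be its size.

The next bound is a variant of the count of singleton-free sets in \cite[Section 6.4]{FMW26b}.

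\begin{lemma}\label{lem:pairs}
For every $u\ge0$, summing over $b,b'$ supported in $V$ with $|b|=|b'|=u$,
\[
\sum_{b,b'}\big|\E_g[\chi_b\chi_{b'}]\big|\le(C\gamma^2n/u)^u.
\]
\end{lemma}

\begin{proof}
The case $u=0$ is trivial. Each term is at most $C^u$. List the $2u$ vertices of the two supports, with multiplicity. By Lemma~\ref{lem:structured}, the term vanishes if some cluster occurs exactly once in this list. Hence the sum is at most $C^uN_u/(u!)^2$, where $N_u$ is the number of sequences in $V^{2u}$ in which no cluster occurs exactly once.

Let $\xi_1,\dots,\xi_t$ be independent, equal to $2$ with probability $1/3$ and to $-1$ otherwise. They have mean zero, and all their moments of order at least two are at least $1$. Expanding the power and then using Proposition~\ref{prop:hyper}, we get
\[
N_u\le\E\Big(\sum_l|V_l|\,\xi_l\Big)^{2u}\le\Big(12u\sum_l|V_l|^2\Big)^u\le(12u\gamma^2n)^u.
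\]
Now use $u!\ge(u/\mathrm e)^u$.
\end{proof}

\subsection{Analyzing the Pseudorandom Part}

\begin{lemma}\label{lem:single}
For small $\gamma$, each function $f_i$ in \eqref{eq:gf} satisfies $\|f_i-1\|_g\le C\gamma^{1/4}+o(1)$.
\end{lemma}

\begin{proof}
Fix the player and drop her index. Discard the vertices covered by $z$, on which $f$ does not depend. Let $M$ denote her matching on the remaining vertices. In this proof, $\Prb$ and $\E$ are conditioned on $\Omega_z$, while $\Prb_A$ and $\E_A$ are conditioned on $A$. By goodness, $|z|\le n/2$, and $\phi=\mathbf 1_A/\Prb[A]$ is at most $2^{\gamma^2n}$.

Expanding the product in \eqref{eq:gf} gives $f=1+\sum_{j\ge1}f^{(j)}$, where
\[
f^{(j)}(x)=\E_A\sum_{F\subseteq M,\ |F|=j}\ \prod_{e\in F}\rho\,\big(w(y_e,x_e)-1\big).
\]
Steps 1 to 4 treat $1\le j\le\gamma n/2$, and Step 5 treats larger $j$.

\paragraph{Step 1: the Fourier coefficients.} Write $\rho(w(y,a)-1)=\sum_b\psi_b(y)\chi_b(a)$, where $b$ ranges over index vectors of length $k$. We have $|\psi_b|\le C$. By \eqref{eq:T1}, each $\psi_b$ has mean zero under $\nu$. By \eqref{eq:T2}, $\psi_b=0$ when $|b|\le1$.

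For a vertex set $U$, let $M(U)$ be the set of edges of $M$ that meet $U$. Put $M(b)=M(\operatorname{supp}b)$. Then $f^{(j)}=\sum_b\widehat f_j(b)\chi_b$, where
\begin{equation}\label{eq:coef}
\widehat f_j(b)=\E_A\Big[\mathbf 1\{|M(b)|=j\}\prod_{e\in M(b)}\psi_{b|_e}(y_e)\Big].
\end{equation}
In particular, $\widehat f_j(b)=0$ unless $2j\le|b|\le kj$.

Let $|U|=u$. There are at most $2^uu^{u-h}$ partitions of $U$ into $h$ blocks, and at most $n^{kh-u}$ ways to extend the blocks to edges. So Proposition~\ref{prop:spread} gives
\begin{equation}\label{eq:cover}
\max\big\{\Prb[\,|M(U)|=h\,],\ \Prb_A[\,|M(U)|=h\,]\big\}\le C^u(u/n)^{u-h}.
\end{equation}

\paragraph{Step 2: a pointwise bound.} Combine \eqref{eq:coef} and \eqref{eq:cover}, using $2j\le|b|\le kj\le n$. This gives
\begin{equation}\label{eq:max}
|\widehat f_j(b)|\le C^j(|b|/n)^{|b|-j}\le C^j(j/n)^j.
\end{equation}

\paragraph{Step 3: an $\ell_1$ bound.} Fix $b^0$ supported in $V$, with support $U$ of size $u\le kj$. We claim that
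\begin{equation}\label{eq:sum}
\sum_{b:\ b|_V=b^0}|\widehat f_j(b)|\le C^j\gamma^{(j-u)^+/2}\,(n/j)^{j-u}.
\end{equation}
Let $\sigma_b$ be the sign of $\widehat f_j(b)$. By \eqref{eq:coef}, the left side equals $\E_AQ$, where
\[
Q=\sum_{b:\ b|_V=b^0}\sigma_b\,\mathbf 1\{|M(b)|=j\}\prod_{e\in M(b)}\psi_{b|_e}(y_e).
\]
Let $\mathcal E_h$ be the event $|M(U)|=h$. Only the values $h\le\min\{u,j\}$ contribute.

Fix a matching $M$ in $\mathcal E_h$, and fix the labels of $M(U)$. Group the terms of $Q$ by the set $F=M(b)$, which contains $M(U)$. There are at most $\binom n{j-h}\le\mathrm e^j(n/j)^{j-h}$ groups. Each group is bounded by $C^j$. It depends only on the labels of $F\setminus M(U)$, and has mean zero in each of them. So under $\Prb$ the groups are orthogonal, and $Q$ has degree at most $j-h$ in the remaining labels.

Put $r=\gamma n/j\ge2$. By Proposition~\ref{prop:hyper}, the conditional $L^r$ norm of $Q$ is at most
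\[
B_h=C^jr^{(j-h)/2}(n/j)^{(j-h)/2}=C^j\gamma^{(j-h)/2}(n/j)^{j-h}.
\]
By H\"older's inequality and the bound $\phi\le2^{\gamma^2n}$,
\[
\E_A\big[|Q|\,\mathbf 1_{\mathcal E_h}\big]\le\Prb_A[\mathcal E_h]^{1-1/r}\big(2^{\gamma^2n}\,\Prb[\mathcal E_h]\big)^{1/r}B_h.
\]
Here $2^{\gamma^2n/r}\le2^j$. By \eqref{eq:cover} and $u\le kj$, both probabilities are at most $C^j(j/n)^{u-h}$. The right side is therefore at most $C^j\gamma^{(j-h)/2}(n/j)^{j-u}$. Summing over $h$ proves \eqref{eq:sum}.

\paragraph{Step 4: the low levels.} Write $f^{(j)}=\sum_{b^0}\chi_{b^0}P_{b^0}$, where $b^0$ is supported in $V$ and $P_{b^0}$ depends only on the coordinates outside $V$. Under $g$, those coordinates have the same joint law as under $\pi$. So for $|b^0|=u$, Parseval's identity together with \eqref{eq:max} and \eqref{eq:sum} gives
\[
\|P_{b^0}\|_g^2\le C^j\gamma^{(j-u)^+/2}(j/n)^u.
\]
Let $f^{(j,u)}$ collect the terms with $|b^0|=u$. The coordinates inside $V$ are independent of those outside. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:pairs},
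\begin{align*}
\|f^{(j,u)}\|_g^2&=\sum_{b^0,b^1}\E_g[\chi_{b^0}\chi_{b^1}]\;\E_g[P_{b^0}P_{b^1}]\\
&\le(C\gamma^2n/u)^u\cdot C^j\gamma^{(j-u)^+/2}(j/n)^u\le C^j\gamma^{j/2}.
\end{align*}
The last step uses $(j/u)^u\le\mathrm e^j$ and $u\le kj$. Summing over $u$ gives $\|f^{(j)}\|_g\le(C\gamma^{1/4})^j$. For small $\gamma$, the levels $1\le j\le\gamma n/2$ thus contribute at most $C\gamma^{1/4}$ in total.

\paragraph{Step 5: the high levels.} For a function $\varphi$ of one label, put
\[
(\mathsf T\varphi)(a)=\E_{y\sim\nu}\big[\varphi(y)\,\rho\,(w(y,a)-1)\big].
\]
By \eqref{eq:T1}, $\mathsf T$ annihilates constants. By \eqref{eq:T2}, its output has mean zero. If $\varphi$ has mean zero, then $\mathsf T\varphi=\rho\,\E_y[\varphi(y)w(y,a)]$. Jensen's inequality, with \eqref{eq:T1} and \eqref{eq:T2}, then gives $\|\mathsf T\varphi\|_2\le\rho\|\varphi\|_2$.

For fixed $M$, let $\phi(M,\cdot)=\sum_{F\subseteq M}\phi_{M,F}$ be the orthogonal decomposition in which $\phi_{M,F}$ depends only on the labels of $F$ and has mean zero in each of them. Then
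\[
f^{(j)}=\E_M\sum_{F\subseteq M,\ |F|=j}\mathsf T^{\otimes F}\phi_{M,F},
\]
where $M$ is uniform. The edges of $M$ are disjoint, so for fixed $M$ the functions $\mathsf T^{\otimes F}\phi_{M,F}$ are orthogonal under $\pi$. Each has norm at most $\rho^{|F|}\|\phi_{M,F}\|_2$.

Hence $\sum_{j>\gamma n/2}f^{(j)}$ has norm at most $\rho^{\gamma n/2}2^{\gamma^2n}$ in $L^2(\pi)$. By Lemma~\ref{lem:structured}, its norm under $g$ is at most $\rho^{\gamma n/2}C^{\gamma^2n}$. For small $\gamma$ this is $o(1)$.
\end{proof}

\subsection{Finishing the Proof}

\begin{proof}[Proof of Lemma~\ref{lem:disc}]
Put $\zeta=1/(200K)$. By Lemma~\ref{lem:single}, for small $\gamma$ we have $\|f_i-1\|_g^2\le\zeta^3$ for every $i$. By Chebyshev's inequality and a union bound, with probability at least $1-K\zeta$ under $g$, all the $f_i$ are at least $1-\zeta$. The $f_i$ are nonnegative, so
\[
Z(R,\omega)=\E_g\prod_{i=1}^Kf_i\ge(1-K\zeta)(1-\zeta)^K\ge\Big(1-\frac1{200}\Big)^2>0.99.\qedhere
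\]
\end{proof}

\end{document}
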